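\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Fur}{\mathcal{F}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SD}{\operatorname{SD}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Symbols in the Sj\"ostrand class $M^{\infty,1}$ give bounded operators on $L^2(\R^d)$, and this class cannot be replaced by $M^{\infty,q}$ with $q>1$ or by $W(\Fur L^1,L^\infty)$. We show that the Weyl quantization, alone among the $\tau$-quantizations, admits an improvement. For every $s>0$ there is $q>1$ such that all Weyl operators with symbols in $W(\Fur L^1_s,L^\infty)\cap M^{\infty,q}$ are bounded, and the critical exponent is $q=1+16^{-(1+o(1))d/s}$ as $s\to0$. We also characterize the number of derivatives needed in the Calder\'on--Vaillancourt theorem when the spectrum of the symbol has dimension $\alpha$. It is $\min\{\alpha,d\}$ for $\tau\ne1/2$. For Weyl operators it is strictly smaller when $\alpha<4d/3$, and it is given exactly by a sum-difference problem which contains that of Bourgain and Katz--Tao. The main tool is a sharp entropy inequality.
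\end{abstract}

\title[Weyl operators beyond the Sj\"ostrand class]{Weyl operators beyond the Sj\"ostrand class and the sum-difference problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
For $\tau\in[0,1]$, the $\tau$-quantization of a symbol $a\in\cS'(\R^{2d})$ is the operator
\[
\Op_\tau(a)f(x)=\iint e^{2\pi i(x-y)\omega}a\big((1-\tau)x+\tau y,\omega\big)f(y)\,dy\,d\omega,\qquad f\in\cS(\R^d).
\]
The value $\tau=0$ gives the Kohn--Nirenberg operator, and $\tau=1/2$ gives the Weyl operator $L_a$.

How much regularity of $a$ is needed for boundedness on $L^2$ has been studied since the theorem of Calder\'on and Vaillancourt \cite{CV}; see \cite{Bo95,Bo99,CM,Su}. In the H\"older--Zygmund scale $C^s(\R^{2d})$, any $s>d$ is enough. A criterion of a different kind is due to Sj\"ostrand \cite{Sj}, who proved boundedness for symbols in the modulation space $M^{\infty,1}$.

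Two attempts to enlarge Sj\"ostrand's class are known to fail. The first is to raise the exponent $1$. Gr\"ochenig and Heil \cite{GH} found unbounded operators with symbols in $M^{\infty,q}$ for every $q>1$. More generally, Cordero and Nicola \cite{CN} proved that all symbols in $M^{p,q}$ give bounded operators on $L^r$ precisely when
\begin{equation}\label{range}
\frac1p\ge\Big|\frac1r-\frac12\Big|+\frac1{q'},\qquad q\le\min\{r,r'\}.
\end{equation}
The second is to exchange the order of the norms which define $M^{\infty,1}$. This leads to the Wiener amalgam space $W(\Fur L^1,L^\infty)$, for which counterexamples are given in \cite{CN}, both for $\tau=0$ and for $\tau=1/2$.

Results for symbols in modulation spaces do not depend on $\tau$. Amalgam spaces are not preserved by a change of quantization \cite{CN}, and the resulting dependence on $\tau$ is studied in \cite{CNT,DT,GCFZ}. However, we know of no regularity threshold for $L^2$-boundedness which separates the Weyl quantization from all the others. In this paper we find two.

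Let $W_s=W(\Fur L^1_s,L^\infty)(\R^{2d})$ be the amalgam space with $s$ additional derivatives. For $s<d$ it contains symbols of unbounded Weyl operators (Remark \ref{star}). Let $q_\tau(s)$ be the supremum of those $q\geq1$ for which $\Op_\tau(a)$ is bounded on $L^2$ for all $a\in W_s\cap M^{\infty,q}$. Our first result is the following (see Theorems \ref{suff} and \ref{nec} and Proposition \ref{notweyl}).

\medskip
{\it Let $0<s<d$. If $\tau\ne1/2$, then $q_\tau(s)=1$. On the other hand $q_{1/2}(s)>1$. Moreover $q_{1/2}(s)\ge\frac83-\frac{4d}{3s}$, and
\begin{equation}\label{asq}
q_{1/2}(s)-1=16^{-(1+o(1))d/s}\qquad\text{as }s\to0.
\end{equation}}

\noindent Thus the two enlargements, which fail separately, succeed together after an arbitrarily small gain of regularity, and they do so only for Weyl operators. The improvement extends to every reflexive modulation space, and it gives bounds on $L^r$ for triples outside \eqref{range}; see Corollary \ref{other}.

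The second result concerns H\"older symbols. We say that $E\subset\R^{2d}$ has \emph{dimension at most $\alpha$} if $|(E+B_1)\cap B_R|=O(R^\alpha)$ as $R\to\infty$. For $0<\alpha\le2d$, let $s_\tau(\alpha)$ be the infimum of those $s>0$ for which $\Op_\tau(a)$ is bounded on $L^2$ whenever $a\in C^s$ and $\supp\hat a$ has dimension at most $\alpha$. The case $\alpha=2d$ is the classical problem.

The answer involves a combinatorial function. For $0<\beta\le1$, let $\kappa(\beta)$ be the least exponent such that
\[
|\Gamma|\le K^{\kappa(\beta)}\sqrt{|A||B|}
\]
whenever $\Gamma\subset A\times B\subset\Z^2$ has at most $K$ elements $(x,y)$, the sums $x+y$ are all distinct, and the differences $x-y$ take at most $K^\beta$ values. We prove the following (see Theorem \ref{cv}).

\medskip
{\it If $\tau\neq1/2$, then $s_\tau(\alpha)=\min\{\alpha,d\}$. For Weyl operators,
\[
s_{1/2}(\alpha)=2d\,\kappa\Big(\frac{\alpha}{2d}\Big)\le\frac d2+\frac{3\alpha}8 .
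\]
We have $s_{1/2}(\alpha)<\min\{\alpha,d\}$ for every $0<\alpha<4d/3$, and
\begin{equation}\label{ass}
\alpha-s_{1/2}(\alpha)=16^{-(1+o(1))d/\alpha}\qquad\text{as }\alpha\to0.
\end{equation}}

\noindent For instance, when $\alpha=d$ the Kohn--Nirenberg operator needs $d$ derivatives, while any number above $7d/8$ suffices for the Weyl operator.

The function $\kappa$ contains the sum-difference exponent $\SD$ of Bourgain \cite{Bou} and Katz--Tao \cite{KT}, which was introduced to bound the dimension of Kakeya sets. Indeed, by Corollary \ref{kakeya},
\[
s_{1/2}(\alpha)\le2d-\alpha\quad\Longleftrightarrow\quad\alpha\le2d/\SD .
\]
The bounds $1.77898\le\SD\le11/6$ are in \cite{Le} and \cite{KT}; see \cite{Fa,Ga,Ta} for recent work. The value of $\SD$ is unknown. Accordingly, we identify $s_{1/2}(\alpha)$ with an extremal quantity, and we compute it only asymptotically. We do not decide boundedness at the critical exponents themselves.

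The mechanism is as follows. A Weyl symbol which oscillates with frequency $\zeta$ near a point $z$ moves a wave packet from $u$ to $v$, where $u+v=2z$ and $u-v$ is determined by $\zeta$. Amalgam norms restrict the number of pairs $(u,v)$ with a given sum, and modulation norms restrict the number of differences. An unbounded operator thus requires a dense graph with many sums and few differences. For $\tau\neq1/2$ the sum is replaced by a different linear form, for which such graphs are easy to find. For $\tau=1/2$ they are excluded by the inequality
\begin{equation}\label{ent}
n\,I(X+Y;X-Y)\le(1+\eta)H(X)+C_\eta4^n\,I(X;X-Y),\qquad n\geq1,
\end{equation}
which we prove for every exchangeable pair of lattice-valued random variables and every $\eta>0$. The base $4$ and the constant $1$ are optimal. They produce the number $16$ in \eqref{asq} and \eqref{ass}.

Several ideas come from earlier work. Sum-difference estimates were applied to Lebesgue bounds for multilinear operators by Christ \cite{Ch}. The passage from norm inequalities to entropy is as in \cite{CCE}. Inequality \eqref{ent} is in the spirit of the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Section 2.6]{TV} and of the entropy estimates for dilates in \cite{Ta}. The exponent $3/8$ comes from the argument of \cite{KT}.

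Section \ref{s2} collects the preliminaries and reduces the problem to matrices. Inequality \eqref{ent} is proved in Section \ref{s3}. Sections \ref{s4} and \ref{s5} contain the sufficient and the necessary conditions for $W_s\cap M^{\infty,q}$. H\"older symbols are treated in Section \ref{s6}.

\medskip
\textbf{Notation.} We use $\hat f(\omega)=\int e^{-2\pi ix\omega}f(x)\,dx$, $T_xf=f(\cdot-x)$, $M_\omega f=e^{2\pi i\omega\cdot}f$, and $\pi(u)=M_{u_2}T_{u_1}$ for $u=(u_1,u_2)\in\R^{2d}$. We put $\cJ u=(u_2,-u_1)$ and $\la u\ra=1+|u|$. The symbol $|E|$ denotes measure or cardinality. Logarithms are to base $2$. Constants in $\lesssim$ may depend on the dimension and on the exponents, but not on scales, matrices or graphs.

\section{Preliminary results}\label{s2}

\subsection{Function spaces}
We refer to \cite{Gr} for the facts in this subsection. Let $V_\varphi a(z,\zeta)=\la a,M_\zeta T_z\varphi\ra$ be the short-time Fourier transform with a nonzero Schwartz window. Then
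\[
\|a\|_{M^{p,q}}=\big\|\,\|V_\varphi a(z,\zeta)\|_{L^p_z}\big\|_{L^q_\zeta},\qquad
\|a\|_{W_s}=\sup_z\int|V_\varphi a(z,\zeta)|\la\zeta\ra^s\,d\zeta .
\]
By $C^s$ we mean $B^s_{\infty,\infty}$.

Fix $\varphi$ with $\hat\varphi\in C_0^\infty((-1,1)^{2d})$ such that the functions $M_\zeta T_z\varphi$, with $z\in\frac12\Z^{2d}$ and $\zeta\in\Z^{2d}$, form a Parseval frame. Every symbol then has the expansion
\begin{equation}\label{frame}
a=\sum_{z,\zeta}V_\varphi a(z,\zeta)\,M_\zeta T_z\varphi\qquad\text{in }\cS'.
\end{equation}
Put $c=|V_\varphi a|$ on this lattice. It vanishes unless $\zeta\in\supp\hat a+(-1,1)^{2d}$. For $R=1,2,4,\dots$, let $c_R$ be its restriction to $R\le\la\zeta\ra<2R$. We use the norms
\[
\|c\|_{[q]}=\Big(\sum_\zeta\sup_zc(z,\zeta)^q\Big)^{1/q},\qquad
\|c\|_{\la p\ra}=\sup_z\Big(\sum_\zeta c(z,\zeta)^p\Big)^{1/p}.
\]
They satisfy
\begin{equation}\label{coef}
\|c_R\|_{[q]}\lesssim\|a\|_{M^{\infty,q}},\quad
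\|c_R\|_{\la1\ra}\lesssim R^{-s}\|a\|_{W_s},\quad
\|c_R\|_{\la2\ra}\lesssim R^{-s}\|a\|_{C^s}.
\end{equation}
The first two estimates follow from $|V_\varphi a|\lesssim|V_\varphi a|\ast|V_\varphi\varphi|$. For the third, $c_R$ depends only on a Littlewood--Paley piece of $a$ whose supremum is $O(R^{-s}\|a\|_{C^s})$. One applies Parseval's identity to the periodization of the product of this piece with $\overline{T_z\varphi}$.

\subsection{Reduction to matrices}
If $T$ has kernel $k(x,y)$, then $\pi(v)T\pi(u)^*$ has kernel $e^{2\pi i(v_2x-u_2y)}k(x-v_1,y-u_1)$. Computing its symbol we find, up to a factor of modulus one,
\begin{equation}\label{cov}
\pi(v)\Op_\tau(\varphi)\pi(u)^*=\Op_\tau(M_\zeta T_z\varphi),
\end{equation}
where $\zeta=\cJ(v-u)$ and
\[
z=z_\tau(u,v)=\big((1-\tau)v_1+\tau u_1,\ \tau v_2+(1-\tau)u_2\big).
\]
The map $(u,v)\mapsto(z,\zeta)$ is a linear isomorphism, and we use it to identify the two pairs of variables.

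\begin{lemma}\label{red}
Let $\psi$ be a Gaussian on $\R^d$ and put $F_f=|V_\psi f|\ast\la\cdot\ra^{-2d-1}$. Then
\[
|\la\Op_\tau(a)f,g\ra|\lesssim\sum_{z,\zeta}c(z,\zeta)F_f(u)F_g(v),\qquad f,g\in\cS(\R^d).
\]
Moreover $\|F_f\|_{L^{r,t}}\lesssim\|f\|_{M^{r,t}}$, and $F_f(u)\lesssim F_f(u')$ for $|u-u'|\le1$.
\end{lemma}
\begin{proof}
The kernel of $\Op_\tau(\varphi)$ is a Schwartz function, so
\[
|\la\Op_\tau(\varphi)\pi(w)\psi,\pi(w')\psi\ra|\lesssim\la w\ra^{-2d-1}\la w'\ra^{-2d-1}.
\]
The inversion formula for $V_\psi$ gives $|\la\Op_\tau(\varphi)\pi(u)^*f,\pi(v)^*g\ra|\lesssim F_f(u)F_g(v)$. Now use \eqref{frame} and \eqref{cov}. The last two assertions follow from the definition of $F_f$.
\end{proof}

For $\tau=1/2$ we have $u+v=2z$ and $u,v\in\frac12\Z^{2d}$. After multiplying $u$ and $v$ by $2$, we regard $c$ as a nonnegative matrix $c(u,v)$ on $\Z^{2d}$. The norm $\|c\|_{[q]}$ then involves suprema over the sets where $u-v$ is constant, and $\|c\|_{\la p\ra}$ involves sums over the sets where $u+v$ is constant. We write $\|c\|$ for the operator norm on $\ell^2$, and we set $\Delta(c)=\{u-v:c(u,v)\ne0\}$. By Lemma \ref{red},
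\begin{equation}\label{sumR}
\|L_a\|_{L^2\to L^2}\lesssim\sum_R\|c_R\|.
\end{equation}
If $\Delta(c)\subset B_R$, a decomposition of $\Z^{2d}$ into cubes of side comparable to $R$ shows that
\begin{equation}\label{loc}
\|c\|\lesssim\sup_Q\|1_Q\,c\,1_Q\|,
\end{equation}
where $Q$ runs over cubes with $|Q|\lesssim R^{2d}$.

\subsection{Entropy}
All random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information. For a positive function $g$, Gibbs' inequality states that
\begin{equation}\label{gibbs}
H(Z)+\E\log g(Z)\le\log\sum_zg(z).
\end{equation}
For independent lattice-valued variables $U,P$, we put
\[
\partial(U;P)=H(U+P)-H(U)=I(U+P;P)\geq0.
\]
The first part of the next lemma is the inequality of Kaimanovich and Vershik \cite{KV}.

\begin{lemma}\label{rules}
For independent variables and an integer $\nu\ge1$ we have

(i) $\partial(U+U';P)\le\partial(U;P)$;

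(ii) $\partial(U;P+P')\le\partial(U;P)+\partial(U;P')$;

(iii) $\partial(U;P)\le\partial(U;U')+\partial(U';P)$;

(iv) $\partial(U_1+\dots+U_\nu;\nu P)\le\sum_j\partial(U_j;P)$.
\end{lemma}
\begin{proof}
Part (i) is the data processing inequality. Part (ii) follows from (i) and the identity $\partial(U;P+P')=\partial(U;P)+\partial(U+P;P')$. For (iii), we have $\partial(U;P)\le\partial(U;U'+P)=\partial(U;U')+\partial(U+U';P)$, and we apply (i). For (iv), the left side is at most $I(U_1+P,\dots,U_\nu+P;P)$, and the variables $U_j+P$ are independent given $P$.
\end{proof}

\subsection{Graphs}
A \emph{graph} is a finite nonempty set $\Gamma\subset\Z^n\times\Z^n$. We denote its two projections by $A$ and $B$, its set of differences by $\Delta(\Gamma)$, and the operator norm of the matrix $1_\Gamma$ by $\rho(\Gamma)$. Thus $\rho(\Gamma)\ge|\Gamma|/\sqrt{|A||B|}$. We say that $\Gamma$ has \emph{distinct sums} if $(x,y)\mapsto x+y$ is injective on it.

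Let $\gamma(K,N)$ be the supremum of $|\Gamma|/\sqrt{|A||B|}$ over all graphs with distinct sums such that $|\Gamma|\le K$ and $|\Delta(\Gamma)|\le N$. Any finite subset of $\Z^n$ is mapped injectively into $\Z$ by some linear form, so the value of $n$ is immaterial. The function of the Introduction is
\[
\kappa(\beta)=\sup_{K>1}\frac{\log\gamma(K,K^\beta)}{\log K}.
\]
The next lemma is the argument of \cite[Section 3]{KT}, with the three cardinalities kept apart.

\begin{lemma}\label{kt}
We have $\gamma(K,N)\le K^{1/4}N^{3/8}$.
\end{lemma}
\begin{proof}
Let $V$ be the set of triples $(x,y,y')$ with $(x,y),(x,y')\in\Gamma$. Then $|V|\ge|\Gamma|^2/|A|$. On $V$ define
\[
f_1=(x-y,x-y'),\qquad f_2=(y,y'),\qquad f_3=(x-y,y').
\]
By \cite[Lemma 2.1]{KT}, the number of chains $(v_0,\dots,v_3)\in V^4$ with $f_j(v_{j-1})=f_j(v_j)$ for $j=1,2,3$ is at least $|V|^4$ divided by the product of the cardinalities of the three ranges. This is at least $|V|^4/(N^3|B|^3)$.

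In such a chain $y_2-y_2'=y_0-y_0'$, and hence $x_3+y_3'=x_2+y_3-(y_0-y_0')$. Since the sums are distinct, $(v_0,x_2,y_3)$ determines $v_3$, then $v_2$, then $v_1$. So there are at most $|V||A||B|$ chains. It follows that $|\Gamma|^6\le|A|^4|B|^4N^3$, that is, $|\Gamma|/\sqrt{|A||B|}\le|\Gamma|^{1/4}N^{3/8}$.
\end{proof}

\section{An entropy inequality}\label{s3}

\begin{theorem}\label{entropy}
For every $\eta>0$ there is $C_\eta\ge1$ such that \eqref{ent} holds for all integers $n\ge1$ and all lattice-valued $X,Y$ such that $(X,Y)$ and $(Y,X)$ have the same law.
\end{theorem}

The idea is to compare two ways of changing the scale of a random walk. Doubling the walk and adding one step increases its entropy by about $I(X+Y;X-Y)$. Running the walk four times as long absorbs this operation.

\begin{proof}
Write $H=H(X)$, $\iota=I(X+Y;X-Y)$ and $\eps=I(X;X-Y)$.

\emph{Step 1: the walk.} Let $(X_t)_{t\in\Z}$ be the stationary Markov chain for which $(X_t,X_{t+1})$ has the law of $(X,Y)$. It is reversible. Put $h_t=H(X_t\,|\,X_0)\le H$ for $t\geq0$. The increments
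\[
h_t'=h_{t+1}-h_t=I(X_1;X_{t+1}\,|\,X_0)
\]
are nonnegative, and they are nonincreasing by data processing. With $\delta_i=h_{4^i}-h_{4^{i-1}}$ for $i\geq1$, we therefore have
\begin{equation}\label{conc}
h'_t\le H/t,\qquad h'_{4^i}\le\tfrac43\,4^{-i}\delta_i,\qquad\sum_i\delta_i\le H.
\end{equation}
The $t$ increments of the chain which follow a time $t_0$ have joint entropy at most $tH(X-Y)$. Given $X_{t_0}$, their joint entropy is $tH(Y|X)=t(H(X-Y)-\eps)$. Hence
\begin{equation}\label{incr}
I\big(X_{t_0};X_{t_0+1}-X_{t_0},\dots,X_{t_0+t}-X_{t_0+t-1}\big)\le t\eps .
\end{equation}

A \emph{leg} $L_t$ is a variable which, conditionally on $X_0$, has the law of $X_t-X_0$. Different legs are taken to be independent given $X_0$. We write $\HH=H(\,\cdot\,|X_0)$, and from now on $\partial$ is formed with $\HH$. Lemma \ref{rules} remains valid, by averaging over $X_0$. Note that $\HH(L_t)=h_t$. By reversibility, $X_t-X_0$ and $X_{-b}-X_0$ form a pair of legs.

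\emph{Step 2: three estimates for legs.} By \eqref{incr},
\[
\HH(L_t-L_b)\le H(X_t-X_{-b})\le h_{t+b}+(t+b)\eps.
\]
Consequently
\begin{equation}\label{minus}
\partial(L_t;-L_b)\le b\,h'_t+(t+b)\eps .
\end{equation}

Next let $\Sigma$ be a sum of $\nu$ legs of length $\ell$. Parts (iii), (ii) and (iv) of Lemma \ref{rules} give
\[
\partial(L_t;\nu L_b)\le\partial(L_t;-\Sigma)+\partial(-\Sigma;\nu L_b)\le\nu\,\partial(L_t;-L_\ell)+\nu\,\partial(L_\ell;-L_b).
\]
Thus, for all positive integers $\nu$ and $\ell$,
\begin{equation}\label{dil}
\partial(L_t;\nu L_b)\le\nu(\ell\,h'_t+b\,h'_\ell)+\nu(t+2\ell+b)\eps .
\end{equation}

Finally, put $L=X_{-t}-X_0$ and $\xi=X_1-X_0$, so that $X_0+X_1=2X_{-t}-(2L-\xi)$. Then
\begin{align*}
\iota&\le I(X_{-t},2L-\xi;\xi)\le I(2L-\xi;\xi)+I(X_{-t};L,\xi)\\
&\le I(2L-\xi;\xi\,|\,X_0)+I(X_0;\xi)+(t+1)\eps .
\end{align*}
Since multiplication by $2$ is injective, $\HH(2L)=h_t$, and we obtain
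\begin{equation}\label{par}
\HH(2L_t-L_1)\ge h_t+\iota-(t+2)\eps .
\end{equation}

\emph{Step 3: repeated doubling.} Fix an even integer $k\ge8/\eta$. For $i\ge1$ put
\[
m=4^i,\qquad\ell=2^km,\qquad t=4^km.
\]
Take legs $\xi_0,\dots,\xi_{k-1}$ of length one, and define $P_0=L_m$ and $P_{j+1}=2P_j-\xi_j$. Let $L_t$ be a further leg. By Lemma \ref{rules}(i) and \eqref{par},
\begin{align*}
\HH(P_{j+1})-\HH(P_j)&=\partial(2P_j;-\xi_j)\ge\partial(2P_j+2L_t;-\xi_j)\\
&\ge\HH(2L_t-\xi_j)-\HH(L_t+P_j)\\
&\ge\iota-(t+2)\eps-\partial(L_t;P_j).
\end{align*}
We also have $\HH(P_k)\le h_t+\partial(L_t;P_k)$. Summing over $j$ gives
\begin{equation}\label{block}
k\iota\le h_t-h_m+\sum_{j=0}^k\partial(L_t;P_j)+O_k(m\eps).
\end{equation}

Write $P_j=2^jL_m-\Xi_j$. Here $\Xi_j$ is a combination of legs of length one, with positive integer coefficients whose sum is less than $2^j$. By Lemma \ref{rules}(ii) and (iii),
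\[
\partial(L_t;P_j)\le\partial(L_t;2^jL_m)+\partial(L_t;-L_m)+\partial(L_m;\Xi_j).
\]
We estimate the three terms up to errors $O_k(m\eps)$, using \eqref{conc}. By \eqref{dil}, the first is at most $\frac43\,2^{j-k}(\delta_{i+k}+\delta_{i+k/2})$. By \eqref{minus}, the second is at most $\frac43\,4^{-k}\delta_{i+k}$. For the third we use Lemma \ref{rules}(ii) and \eqref{dil} with intermediate length $2^i$. This gives the bound $2^j(2^ih'_m+h'_{2^i})\le2^{j+1-i}H$. Hence \eqref{block} becomes
\[
k\iota\le(\delta_{i+1}+\dots+\delta_{i+k})+3\delta_{i+k/2}+4\delta_{i+k}+2^{k+2-i}H+O_k(4^i\eps).
\]
Adding these inequalities for $i=k+3,\dots,k+n+2$, we get
\[
nk\iota\le(k+8)H+O_k(4^n\eps).
\]
Division by $k$ gives \eqref{ent}.
\end{proof}

\section{Beyond the Sj\"ostrand class: sufficient conditions}\label{s4}

We begin with two propositions on matrices.

\begin{proposition}\label{matrix}
Let $\eta>0$ and $n\ge1$, and put $\theta=n/(C_\eta4^n)$ and $\sigma=2d(1+\eta)/n$. Let $c$ be a nonnegative matrix on $\Z^{2d}$ with $\Delta(c)\subset B_R$ and $|\Delta(c)|\le N$, where $R\geq1$. Then, for $1\le q<\infty$,
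\begin{align}
\|c\|&\lesssim R^{2d/q'+\theta\sigma}\,\|c\|_{[q]}^{1-\theta}\,\|c\|_{\la1\ra}^{\theta},\label{m1}\\
\|c\|&\lesssim N^{1-\theta}R^{\theta\sigma}\,\|c\|_{\la2\ra}.\label{m2}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{loc} we may suppose that $c\neq0$ is supported in $Q\times Q$ with $|Q|\lesssim R^{2d}$. Adding the transpose, which at most doubles $N$ and the norms, we may suppose that $c$ is symmetric. Then $\|c\|=\sum c(u,v)F(u)F(v)$ for a nonnegative unit vector $F$.

Let $(X,Y)$ have the law $c(u,v)F(u)F(v)/\|c\|$, which is symmetric. Put $D=X-Y$ and $S=X+Y$, and let $\iota,\eps$ be as in Section \ref{s3}. Applying \eqref{gibbs} to $F^2$, we get
\begin{align*}
\log\|c\|&=H(X,Y)+\E\log c(X,Y)+2\,\E\log F(X)\\
&\le H(Y|X)+\E\log c(X,Y)=H(D)-\eps+\E\log c(X,Y).
\end{align*}
We apply \eqref{gibbs} twice more, first to $D$ and then to $D$ conditioned on $S$:
\[
\E\log c\le\log\|c\|_{[q]}-\frac{H(D)}q,\qquad
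\E\log c\le\log\|c\|_{\la p\ra}-\frac{H(D)-\iota}p .
\]
Therefore
\begin{align}
\log\|c\|&\le\log\|c\|_{[q]}+H(D)/q'-\eps,\label{a1}\\
\log\|c\|&\le\log\|c\|_{\la1\ra}+\iota-\eps,\label{a2}\\
\log\|c\|&\le\log\|c\|_{\la2\ra}+\tfrac12H(D)+\tfrac12\iota-\eps.\label{a3}
\end{align}
Both $H(X)$ and $H(D)$ are at most $2d\log R+O(1)$. In particular, Theorem \ref{entropy} gives
\[
\theta\iota-\eps\le\theta\sigma\log R+O(1).
\]
The average of \eqref{a1} and \eqref{a2} with weights $1-\theta$ and $\theta$ now proves \eqref{m1}. For \eqref{m2} we use \eqref{a3}, together with $\theta\le1/4$ and $\iota\le H(D)\le\log(2N)$.
\end{proof}

Given $s>0$, we shall take $n=\lceil2d(1+\eta)/s\rceil+1$. Then $s-\sigma\ge s/n$, so that
\begin{equation}\label{gain}
\theta(s-\sigma)\ge\delta_\eta(s):=\frac{s}{16\,C_\eta}\,16^{-(1+\eta)d/s}.
\end{equation}

\begin{proposition}\label{comb}
Let $c$, $R$ and $N$ be as in Proposition \ref{matrix}. Then
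\[
\|c\|\lesssim(\log2R)^2\,\gamma(CR^{2d},N)\,\|c\|_{\la2\ra},
\]
where $C$ depends only on $d$.
\end{proposition}
\begin{proof}
Localize to a cube $Q$ as before. Put $K=CR^{2d}\ge|Q+Q|$ and $\gamma=\gamma(K,N)$. For $A,B\subset Q$, let $m(z)$ be the number of pairs $(u,v)\in A\times B$ with $u+v=z$ and $u-v\in\Delta(c)$. The Cauchy--Schwarz inequality gives
\[
\sum_{A\times B}c(u,v)\le\|c\|_{\la2\ra}\sum_z\sqrt{m(z)}.
\]

Fix an integer $m\ge1$. Form a random set $A'\subset A$ by keeping each point independently with probability $1/m$. If $m(z)\ge m$, then with probability at least $1/2$ some pair with sum $z$ has $u\in A'$. Choose one surviving pair for each $z$ that has one. These pairs have distinct sums, so there are at most $\gamma\sqrt{|A'||B|}$ of them. Taking expectations,
\[
|\{z:m(z)\ge m\}|\le2\gamma\sqrt{|A||B|/m}.
\]
Multiplying by $m^{-1/2}$ and summing over $m\le K$, we obtain
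\[
\sum_z\sqrt{m(z)}\lesssim\gamma\log(2R)\sqrt{|A||B|}.
\]
We pass from indicator functions to arbitrary nonnegative vectors on $Q$ by the layer cake formula and the elementary bound $\int_0^\infty|\{F>\lambda\}|^{1/2}d\lambda\lesssim(\log2R)^{1/2}\|F\|_{\ell^2(Q)}$.
\end{proof}

\begin{theorem}\label{suff}
Let $0<s<d$ and $q\ge1$. Assume that
\[
\frac{2d}{q'}<\delta_\eta(s)\ \text{ for some }\eta>0,\qquad\text{or that}\qquad q<\frac83-\frac{4d}{3s}.
\]
Then every $a\in W_s\cap M^{\infty,q}$ gives a bounded Weyl operator on $L^2(\R^d)$, and
\[
\|L_a\|_{L^2\to L^2}\lesssim\|a\|_{W_s}+\|a\|_{M^{\infty,q}}.
\]
\end{theorem}
\begin{proof}
By \eqref{coef} we may normalize $a$ so that $\|c_R\|_{[q]}\le1$ and $\|c_R\|_{\la1\ra}\le R^{-s}$. In view of \eqref{sumR}, it is enough to show that
\begin{equation}\label{decay}
\|c_R\|\lesssim R^{-\delta}\qquad\text{for some }\delta>0 .
\end{equation}
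Under the first assumption, \eqref{m1} and \eqref{gain} give this with $\delta=\delta_\eta(s)-2d/q'$.

Under the second we have $q<4/3$. Split $c_R$ into the pieces on which $\lambda<c_R\le2\lambda$, where $\lambda\le R^{-s}$ is dyadic. Such a piece has at most $\lambda^{-q}$ differences, and its $\la2\ra$-norm is at most $(2\lambda R^{-s})^{1/2}$. By Proposition \ref{comb} and Lemma \ref{kt}, its operator norm is
\[
\lesssim(\log2R)^2R^{(d-s)/2}\lambda^{1/2-3q/8}.
\]
Summing over $\lambda$ gives $\|c_R\|\lesssim(\log2R)^2R^{d/2-s(1-3q/8)}$. The last exponent is negative by assumption.
\end{proof}

The power decay in \eqref{decay} allows us to pass to other spaces.

\begin{corollary}\label{other}
Let $0<s<d$.

(i) For all $1<r,t<\infty$ there is $q>1$ such that $L_a$ is bounded on $M^{r,t}(\R^d)$ for every $a\in W_s\cap M^{\infty,q}$.

(ii) Let $q$ be as in Theorem \ref{suff} and let $p<\infty$. For $r$ in a neighbourhood of $2$, the operator $L_a$ is bounded on $L^r(\R^d)$ for every $a\in W_s\cap M^{p,q}$.
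\end{corollary}
\begin{proof}
(i) Estimate \eqref{decay} holds with one fixed $\delta$ for all $q$ close to $1$. The matrix $c_R$ is dominated by a convolution, so its norm on every mixed-norm space $\ell^{r_1,t_1}$ is at most $\|c_R\|_{[1]}\lesssim R^{2d/q'}$. By interpolation, its norm on $\ell^{r,t}$ is $\lesssim R^{-(1-\vartheta)\delta+2d\vartheta/q'}$ for some $\vartheta=\vartheta(r,t)<1$. This is summable when $q$ is close to $1$, and Lemma \ref{red} applies.

(ii) Increasing $p$, we may suppose that $p\ge q$. Then $\sum c^p\lesssim1$. Let $a_{R,\lambda}$ be the part of \eqref{frame} in which $R\le\la\zeta\ra<2R$ and $\lambda<c\le2\lambda$. Its Weyl operator has norm
\[
\lesssim\min\{R^{-\delta},\lambda R^{2d}\}\lesssim(\lambda/R)^{\mu}
\]
on $L^2$, for some $\mu>0$. It consists of $O(\lambda^{-p})$ terms, so by \eqref{cov} its norm on $L^1$ and on $L^\infty$ is $O(\lambda^{1-p})$. By the Riesz--Thorin theorem, its norm on $L^r$ is $\lesssim(\lambda/R)^{\mu(1-\vartheta)}\lambda^{(1-p)\vartheta}$, where $\vartheta=|1-2/r|$. For small $\vartheta$ this is summable over dyadic $R\geq1$ and $\lambda\lesssim1$.
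\end{proof}

When $p>q'$, none of the triples $(p,q,r)$ in (ii) satisfies \eqref{range}.

\section{Beyond the Sj\"ostrand class: necessary conditions}\label{s5}

If every symbol in one of our Banach spaces gives a bounded operator, then the closed graph theorem yields a uniform estimate. It is therefore enough to violate such an estimate. The test symbols are built from graphs.

\begin{lemma}\label{symbol}
Let $\cG\subset\Z^{2d}\times\Z^{2d}$ be a graph with $\Delta(\cG)\subset B_R$, $R\ge1$. Suppose that the points $z_\tau(u,v)$, $(u,v)\in\cG$, are at mutual distance at least $\delta_0$. Then there is $a\in\cS(\R^{2d})$, with $\supp\hat a\subset-\cJ\Delta(\cG)+[-1,1]^{2d}$, such that
\[
\|a\|_{W_s}+\|a\|_{C^s}\lesssim R^s,\qquad\|a\|_{M^{\infty,q}}\lesssim|\Delta(\cG)|^{1/q},\qquad\|\Op_\tau(a)\|_{L^2\to L^2}\gtrsim\rho(\cG).
\]
The constants depend on $\delta_0$, but not on $\cG$ or $R$.
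\end{lemma}
\begin{proof}
Let $\epsilon_u$ and $\epsilon'_v$ be two independent families of random signs, and define $a$ by
\[
\Op_\tau(a)=\sum_{(u,v)\in\cG}\epsilon_u\epsilon'_v\,\pi(v)\Op_\tau(\varphi)\pi(u)^*.
\]
By \eqref{cov}, $a$ is a sum of functions $M_\zeta T_z\varphi$ with coefficients of modulus one and separated centres $z$. The assertion on the spectrum follows, and so does $\|a\|_\infty\lesssim1$, which gives the bound in $C^s$. The bounds in $W_s$ and $M^{\infty,q}$ follow from
\begin{equation}\label{vbound}
|V_\varphi a(z',\zeta')|\le\sum_{(u,v)\in\cG}|V_\varphi\varphi(z'-z,\zeta'-\zeta)|.
\end{equation}
All of these hold for every choice of signs.

Choose $f_0,g_0\in\cS(\R^d)$ with $\la\Op_\tau(\varphi)f_0,g_0\ra=1$. Choose nonnegative unit vectors $F,G$ with $\sum_\cG F(u)G(v)=\rho(\cG)$. The functions
\[
f=\sum_u\epsilon_uF(u)\pi(u)f_0,\qquad g=\sum_v\epsilon'_vG(v)\pi(v)g_0
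\]
have $L^2$ norms $O(1)$. The expectation of $\la\Op_\tau(a)f,g\ra$ equals $\rho(\cG)$, so some choice of signs gives the last estimate.
\end{proof}

\begin{remark}\label{star}\rm
Take $\tau=1/2$ and $\cG=\{0\}\times\{1,\dots,n\}^{2d}$. Then $\rho(\cG)=n^d$ and $R\lesssim n$. So for $s<d$ the space $W_s$ alone does not guarantee boundedness.
\end{remark}

\begin{proposition}\label{notweyl}
Let $\tau\ne1/2$, $0<s<d$, $1<q<\infty$, $q'<p\le\infty$ and $1<r<\infty$. Then there is $a\in W_s\cap M^{p,q}$ such that $\Op_\tau(a)$ is unbounded on $L^r$. In particular $q_\tau(s)=1$.
\end{proposition}
\begin{proof}
Consider the complete bipartite graph
\begin{equation}\label{diag}
\cG_n=\big\{((j,j),(k,k)):\ j,k\in\{1,\dots,n\}^d\big\}.
\end{equation}
On it $z_\tau=(\tau j+(1-\tau)k,\ (1-\tau)j+\tau k)$. This linear map of $(j,k)$ is invertible because $\tau\ne1/2$, so the centres are uniformly separated. We have $\rho(\cG_n)=n^d$, $|\Delta(\cG_n)|\le(2n)^d$ and $R\lesssim n$.

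Apply the construction of Lemma \ref{symbol} with $F=G=n^{-d/2}$. The wave packets in $f$ have distinct spatial centres, and so do those in $g$. Hence $\|f\|_r\|g\|_{r'}\lesssim1$, and the norm of $\Op_\tau(a)$ on $L^r$ is $\gtrsim n^d$. Each difference occurs at most $n^d$ times, so \eqref{vbound} gives $\|a\|_{M^{p,q}}\lesssim n^{d/p+d/q}$. Also $\|a\|_{W_s}\lesssim n^s$. Both quantities are $o(n^d)$.
\end{proof}

For Weyl operators we need graphs with distinct sums inside a small cube. We obtain them by a random projection, as in Ruzsa's modelling lemma; see \cite{TV}.

\begin{lemma}\label{model}
Let $\Gamma\subset\Z^2$ have distinct sums, and let $K>1$ and $|\Gamma|\le K$. For every large $n$ there is a graph $\cG\subset\{0,\dots,R-1\}^{4d}$ with distinct sums such that
\[
R^{2d}\asymp K^n,\qquad|\Delta(\cG)|\le2^{2d}|\Delta(\Gamma)|^n,\qquad\rho(\cG)\ge\tfrac12\rho(\Gamma)^n.
\]
\end{lemma}
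\begin{proof}
Choose a prime $R$ with $2K^n\le R^{2d}\le2^{2d+1}K^n$. For large $n$, distinct sums of $\Gamma$ remain distinct modulo $R$. Let $\phi:\Z^n\to(\Z/R\Z)^{2d}$ be a uniformly random homomorphism. Call $(x,y)\in\Gamma^n$ \emph{good} if no other element of $\Gamma^n$ has the same value of $\phi(x+y)$. Each element fails to be good with probability at most $K^nR^{-2d}\le1/2$.

Take nonnegative unit vectors with $\sum_{\Gamma^n}F(x)G(y)=\rho(\Gamma)^n$. For some $\phi$, the good pairs carry at least half of this sum. Let $\cG$ be the set of their images $(\phi(x),\phi(y))$, represented in $\{0,\dots,R-1\}^{4d}$. Its sums are distinct, since they are distinct modulo $R$. A residue class contains at most $2^{2d}$ of its differences. Finally, we test $1_\cG$ on the unit vector $u\mapsto(\sum_{\phi(x)=u}F(x)^2)^{1/2}$ and on the analogous vector formed from $G$.
\end{proof}

Our basic example is the path with $m\ge2$ edges,
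\[
\Gamma_m=\{(\lceil j/2\rceil,\lfloor j/2\rfloor):0\le j<m\}.
\]
It has distinct sums and two differences, and $\rho(\Gamma_m)=2\cos\frac\pi{m+2}$. Since $-\log\cos x\le x^2$ on $[0,\pi/4]$, we have
\begin{equation}\label{path}
\log\rho(\Gamma_m)\ge1-\pi^2K^{-2}\qquad\text{if }m=\lfloor K\rfloor,\ K\ge2 .
\end{equation}

\begin{theorem}\label{nec}
Let $s>0$ be small enough. If $L_a$ is bounded on $L^2$ for every $a\in W_s\cap M^{\infty,q}$, then
\[
1/q'\le4\pi^2\,16^{-d/s}.
\]
Consequently \eqref{asq} holds.
\end{theorem}
\begin{proof}
Put $K=2^{2d/s-1}$ and $m=\lfloor K\rfloor$. Apply Lemmata \ref{model} and \ref{symbol} to $\Gamma_m$. The uniform estimate gives $\rho(\Gamma_m)^n\lesssim K^{ns/2d}+2^{n/q}$ for all large $n$. By \eqref{path},
\[
1-4\pi^2\,16^{-d/s}\le\log\rho(\Gamma_m)\le\max\Big\{1-\frac s{2d},\ \frac1q\Big\}.
\]
For small $s$ the left side exceeds $1-s/2d$, which proves the first claim. The matching lower bound for $q_{1/2}(s)$ comes from Theorem \ref{suff}, in which $\eta>0$ is arbitrary.
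\end{proof}

\begin{remark}\rm
This also shows that Theorem \ref{entropy} is sharp. Suppose that \eqref{ent} held with a base smaller than $4$, or with a constant smaller than $1$ in place of $1+\eta$. Then the proof of Theorem \ref{suff} would give a lower bound for $q_{1/2}(s)$ contradicting Theorem \ref{nec}.
\end{remark}

\section{H\"older symbols with thin spectrum}\label{s6}

We now determine the exponents $s_\tau(\alpha)$. The lower bounds rest on the following observation.

\begin{lemma}\label{glue}
Suppose that there are graphs $\cG_j$ as in Lemma \ref{symbol}, with a fixed $\delta_0$ and with radii $R_j\to\infty$, such that $|\Delta(\cG_j)|\lesssim R_j^\alpha$ and $\rho(\cG_j)\gtrsim R_j^{\,b}$. Then $s_\tau(\alpha)\ge b$.
\end{lemma}
\begin{proof}
Passing to a subsequence, we may assume that $R_{j+1}\ge2R_j$. Translate the second vertex of every edge of $\cG_j$ by one fixed integer vector of length between $2R_j$ and $3R_j$. This preserves $\rho(\cG_j)$ and the separation of the centres, and it ensures that $R_j\le|u-v|\le4R_j$. The closed set
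\[
E=\bigcup_j\big(-\cJ\Delta(\cG_j)+[-1,1]^{2d}\big)
\]
then has dimension at most $\alpha$. For $s<b$, Lemma \ref{symbol} shows that no uniform estimate holds on the Banach space $\{a\in C^s:\supp\hat a\subset E\}$. Hence this space contains the symbol of an unbounded operator.
\end{proof}

\begin{theorem}\label{cv}
Let $0<\alpha\le2d$.

(i) If $\tau\ne1/2$, then $s_\tau(\alpha)=\min\{\alpha,d\}$.

(ii) We have $s_{1/2}(\alpha)=2d\,\kappa(\alpha/2d)$.

(iii) For every $\eta>0$,
\[
\alpha\big(1-\pi^2\,16^{-d/\alpha}\big)\le s_{1/2}(\alpha)\le\min\Big\{\alpha-\delta_\eta(\alpha),\ \frac d2+\frac{3\alpha}8\Big\}.
\]
In particular $s_{1/2}(\alpha)<\min\{\alpha,d\}$ for $\alpha<4d/3$, and \eqref{ass} holds.
\end{theorem}
\begin{proof}
Let $a\in C^s$ have spectrum of dimension at most $\alpha$. Then $c_R$ involves $N\lesssim R^\alpha$ frequencies, and $\|c_R\|_{\la2\ra}\lesssim R^{-s}$ by \eqref{coef}.

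(i) We estimate the sum $\sum c_RF_f(u)F_g(v)$ of Lemma \ref{red} in two ways. For fixed $\zeta$, the points $u$ and $v$ are translates of $z$. The Cauchy--Schwarz inequality in $z$ therefore gives the bound $NR^{-s}\|f\|_2\|g\|_2$, up to a constant.

Alternatively, split the $z$-space into cubes $Q$ of side $R$. The points $(u,v)$ form a lattice in $\R^{4d}$. If $z\in Q$ and $|\zeta|\le2R$, then $u$ and $v$ lie in a fixed concentric dilate $Q^*$ of $Q$. Hence the part of the sum with $z\in Q$ is
\[
\lesssim R^{-s}\sum_{z\in Q}\Big(\sum_{|\zeta|\le2R}F_f(u)^2F_g(v)^2\Big)^{1/2}\lesssim R^{d-s}\|F_f\|_{L^2(Q^*)}\|F_g\|_{L^2(Q^*)}.
\]
Summing over $Q$ and then over $R$, we conclude that $s_\tau(\alpha)\le\min\{\alpha,d\}$.

For the converse, apply Lemma \ref{glue} to the graphs \eqref{diag} with radii $R=\sqrt{2d}\,n^{\max\{1,d/\alpha\}}$. Both $\rho(\cG_n)$ and $|\Delta(\cG_n)|$ are comparable to $R^{\min\{\alpha,d\}}$.

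(ii) Put $\beta=\alpha/2d$. For a large constant $C$, the number $K=CR^{2d}$ satisfies $N\le K^\beta$. Proposition \ref{comb} then gives
\[
\|c_R\|\lesssim(\log2R)^2R^{2d\kappa(\beta)-s},
\]
so $s_{1/2}(\alpha)\le2d\kappa(\beta)$ by \eqref{sumR}.

Conversely, let $\Gamma\subset\Z^2$ have distinct sums, with $|\Gamma|\le K$ and $|\Delta(\Gamma)|\le K^\beta$ for some $K>1$. The graphs of Lemma \ref{model} satisfy $|\Delta(\cG)|\lesssim R^\alpha$. Lemma \ref{glue} yields
\begin{equation}\label{lower}
s_{1/2}(\alpha)\ge2d\,\frac{\log\rho(\Gamma)}{\log K}.
\end{equation}
Since $\rho(\Gamma)\ge|\Gamma|/\sqrt{|A||B|}$, the supremum of the right side is at least $2d\kappa(\beta)$.

(iii) The lower bound is \eqref{lower} for the path $\Gamma_{\lfloor K\rfloor}$ with $K=2^{2d/\alpha}$, combined with \eqref{path}. By \eqref{m2} and \eqref{gain}, the latter with $\alpha$ in place of $s$, we have $\|c_R\|\lesssim R^{\alpha-\delta_\eta(\alpha)-s}$. This gives the first upper bound. The second follows from (ii) and Lemma \ref{kt}.
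\end{proof}

Let $\SD$ be the least exponent such that $|\Gamma|\le N^{\SD}$ for every graph with distinct sums for which $|A|$, $|B|$ and $|\Delta(\Gamma)|$ are at most $N$. Up to the change of sign $y\mapsto-y$, this is the exponent studied in \cite{Bou,KT}, which is written $\SD(\{0,1,\infty\};-1)$ in \cite{Ta}.

\begin{corollary}\label{kakeya}
For $0<\alpha\le2d$ we have $s_{1/2}(\alpha)\le2d-\alpha$ if and only if $\alpha\le2d/\SD$.
\end{corollary}
\begin{proof}
By Theorem \ref{cv}, we must show that $\kappa(\beta)\le1-\beta$ if and only if $\beta\le1/\SD$.

If $\beta>1/\SD$, there are $\Gamma$ and $N$ as in the definition of $\SD$ with $|\Gamma|>N^{1/\beta}$. With $K=|\Gamma|$ we have $|\Delta(\Gamma)|\le K^\beta$ and $|\Gamma|/\sqrt{|A||B|}\geq K/N>K^{1-\beta}$. Thus $\kappa(\beta)>1-\beta$.

Now let $\beta\le1/\SD$, and let $\Gamma$ have distinct sums, with $|\Gamma|\le K$ and $|\Delta(\Gamma)|\le K^\beta$. Replacing $\Gamma$ by its product with the transposed graph, and $K$ by $K^2$, we may assume that $|A|=|B|$. If $|A|\ge K^\beta$, then $|\Gamma|/|A|\le K^{1-\beta}$. Otherwise take the union of $t=\lfloor K^\beta/|A|\rfloor$ translates of $\Gamma$ by widely separated vectors of the form $(w,w)$. This graph has distinct sums, and its two projections and its set of differences have at most $K^\beta$ elements. Hence $t|\Gamma|\le K^{\beta\SD}\le K$, and $|\Gamma|/|A|\le2K^{1-\beta}$. The factor $2$ is removed by applying this estimate to the Cartesian powers of $\Gamma$.
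\end{proof}

\end{document}
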